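# The Gelfand–Gindikin program for semisimple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a real form of a simply connected complex semisimple group $G_\mathbb C$. To each Weyl chamber of each Cartan subalgebra we attach a bi-invariant tube in $G_\mathbb C$ with edge $G$. We prove that $L^2(G)$ is the orthogonal sum of the boundary values of Hilbert spaces of Dolbeault cohomology classes on these tubes. Conversely, the $L^2$ boundary value of a square-integrable closed form on a tube lies in the series of the corresponding Cartan subalgebra. The main step is an analytic continuation of an arbitrary discrete series representation as an operator-valued $\bar\partial$-closed form.

## 1. Introduction

Harish-Chandra's Plancherel theorem splits $L^2(G)$ into series $L^2_{\mathfrak h}(G)$, one for each conjugacy class of Cartan subalgebras. Gelfand and Gindikin [GG] proposed that each series should consist of boundary values from its own tubes in $G_\mathbb C$. On tubes that are not Stein, $\bar\partial$-cohomology should replace holomorphic functions; see also [Gi1].

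The following cases were known.

* The series have been separated for $SL(2,\mathbb R)$ [GG, Gi2, FL] and, by Gindikin and Molchanov, for hyperboloids (see the account in [Ne]).
* The holomorphic discrete series is a Hardy space of functions, by Olshanski [Ol] and Stanton [St]. This extends to compactly causal symmetric spaces [HÓØ].
* Gindikin, Krötz and Ólafsson [GKÓ1, GKÓ2] realized a multiplicity-free part of the most continuous spectrum of a non-compactly causal space by holomorphic functions. They point out in [GKÓ1] that such Hardy spaces reach only the holomorphic and antiholomorphic discrete series.

In addition, Neretin [Ne] computed the projections onto the series of $U(p,q)$ from characters, Gindikin and Ishi [GI] built cohomological Hardy spaces for certain flat tubes, and the Levi geometry of bi-invariant domains was determined in [FG, Mi]. To my knowledge, no boundary value realization of the non-holomorphic discrete series or of the continuous series was known for a general group. We give one for every series. The program does not prescribe function spaces, so we begin by defining them.

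### Tubes

Let $K\subset G$ be maximal compact, and let $\mathfrak h=\mathfrak t\oplus\mathfrak a$ be a Cartan subalgebra stable under the Cartan involution. Put $H=Z_G(\mathfrak h)$. Let $\mathfrak c$ be an open Weyl chamber of the complex root system in $i\mathfrak t\oplus\mathfrak a$, a space we identify with its dual by the Killing form. There are finitely many pairs $(\mathfrak h,\mathfrak c)$ up to conjugacy, and we fix representatives.

For $Y=Y_1+Y_2\in i\mathfrak t\oplus\mathfrak a$ put $\tilde Y=Y_1+iY_2\in i\mathfrak h$ and $e_Y=\exp(-\tilde Y)$. Define
$$\mathfrak c_0=\{Y\in\mathfrak c:|\alpha(Y_2)|<\pi/2\text{ for all roots }\alpha\},\qquad C=\mathrm{Ad}(G)\tilde{\mathfrak c}_0,\qquad D=D_{\mathfrak c}=G\,e_{\mathfrak c_0}G .$$
Each $\tilde Y$ is regular and $N_G(\mathfrak h)/H$ acts freely on chambers, so $C\cong G/H\times\mathfrak c_0$ is open in $i\mathfrak g$. For $z=g\exp(-y)$ with $y\in C$ we have $\bar z^{-1}z=\exp(-2y)$, and the eigenvalues of $\mathrm{ad}\,2y$ have imaginary part in $(-\pi,\pi)$. Hence $D$ is open, $G\backslash D=C$, and
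$$D\cong G\times C\cong (G\times G)/\Delta H\times\mathfrak c_0. \tag{1}$$
Put $q=\dim K-\dim\mathfrak t$. The orbit $\gamma_Y=\mathrm{Ad}(K)\tilde Y$ is an orientable $q$-cycle in $C$. Its preimage $\Gamma_Y=Ge_YK$ collapses onto $G$ as $Y\to0$.

### Boundary values

Embed $G_\mathbb C$ in some $SL(d,\mathbb C)$ so that $G$ consists of real matrices. Let $dz$ be the holomorphic volume form extending Haar measure. A *test function* is a holomorphic function $\varphi$ on $G\exp B$, for some small $K$-invariant ball $B\subset i\mathfrak g$ about $0$, such that $\|z\|^k\varphi(z)$ is bounded for every $k$.

A form $\omega$ on $D$ is *moderate* if for each compact $\Omega\subset D$ some $\|z\|^{-k}|\omega|$ is integrable on $G\Omega$, in a left-invariant metric. Derivatives are taken in the sense of currents. For a moderate $\bar\partial$-closed $(0,q)$-form set
$$\langle b\omega,\varphi\rangle=\int_{\Gamma_Y}\varphi\,dz\wedge\omega:=\int_D\varphi\,dz\wedge\omega\wedge\tau. \tag{2}$$
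Here $\gamma_Y\subset B$, and $\tau$ is a Thom form of $\gamma_Y$ with compact support in $C\cap B$. By Stokes' theorem, with cutoffs along $G$, this is independent of $Y$ and $\tau$, and it vanishes if $\omega=\bar\partial\eta$ with $\eta$ moderate. Since $G$ is connected, $b$ is $G\times G$-equivariant.

We write $b\omega=f$ if $\langle b\omega,\varphi\rangle=\int_Gf\varphi$ for all test functions. Signs depending only on dimensions and orientations are suppressed throughout.

### The Plancherel theorem

Let $M$ be the connected semisimple part of $Z_G(\mathfrak a)$. It has a compact Cartan subgroup and a simply connected complexification. Put $L=MH$; then $L=MZ_L$, where $Z_L$ is the centre of $L$. Choose a parabolic subgroup with Levi factor $Z_G(\mathfrak a)$ and unipotent radical $N$. Put $P=LN$ and $\delta=\det\mathrm{Ad}|_{\mathfrak n}$. The group $K\cap L$ has determinant one on $\mathfrak k$ and on $\mathfrak k\cap\mathfrak l$, so $\delta>0$ and $G/P$ is orientable.

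Write $Y=Y_M+Y_Z$ according to $\mathfrak l=\mathfrak m\oplus\mathfrak z_L$. Consider representations $\sigma=\pi_\lambda\otimes\zeta$ of $L$, where $\pi_\lambda$ is the discrete series representation of $M$ with Harish-Chandra parameter $\lambda$ and $\zeta$ is a unitary character of $Z_L$. Put
$$\Lambda_\sigma(Y)=\lambda(Y_M)+d\zeta(\tilde Y_Z),\qquad \pi_\sigma=\mathrm{Ind}_P^G\sigma .$$
Let $\widehat L_{\mathfrak c}$ be the set of these data with $\Lambda_\sigma\in\mathfrak c$. Harish-Chandra's theorem ([HC]; [Kn, Ch. XII–XIII]) gives
$$L^2(G)=\bigoplus_{(\mathfrak h,\mathfrak c)}L^2_{\mathfrak c}(G),\qquad L^2_{\mathfrak c}(G)\cong\int^\oplus_{\widehat L_{\mathfrak c}}\mathrm{HS}(\pi_\sigma)\,\mu(\sigma)\,d\sigma ,$$
with $\int_G f\varphi=\int\mathrm{tr}(\pi_\sigma(\varphi)\hat f_\sigma)\mu(\sigma)d\sigma$. Here HS denotes Hilbert–Schmidt operators, $d\sigma$ is counting measure times Lebesgue measure, and $\mu$ is bounded by a polynomial in $|\Lambda_\sigma|$. The series $L^2_{\mathfrak h}(G)$ is the sum of the $L^2_{\mathfrak c}(G)$ belonging to $\mathfrak h$.

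### Square-integrable forms

If $H$ is compact, $D$ has a $G\times G$-invariant Hermitian metric. Then $\mathcal F(D)$ denotes the space of all $\bar\partial$-closed $(0,q)$-forms that are square integrable on $Ge_\kappa G$ for each compact $\kappa\subset\mathfrak c$.

If $H$ is not compact there is no invariant metric, and we use forms that are constant along horospheres. Let $D^L=Le_{\mathfrak c_0}L$. It has an $L\times L$-invariant metric, because $\Delta Z_L$ acts trivially and $H/Z_L$ is compact. By (1), $D$ fibres over $G/P\times G/P$ with complex fibres $g_1D^Pg_2^{-1}$, where
$$D^P=ND^LN=N_\mathbb C D^L .$$
The last equality follows from $\mathfrak n_\mathbb C=\mathfrak n\oplus\mathrm{Ad}(e_Y)\mathfrak n$, applied along the lower central series. Thus $D$ is ruled by the horospheres $g_1N_\mathbb C\,l\,g_2^{-1}$.

Let $\beta(g_1,g_2)$ be a measurable family of $\bar\partial$-closed $(0,q-\dim N)$-forms on $D^L$ satisfying
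$$\beta(g_1l_1n_1,g_2l_2n_2)=\delta(l_1l_2)^{-1/2}\,(l\mapsto l_1ll_2^{-1})^*\beta(g_1,g_2), \tag{3}$$
$$\|\beta\|_\kappa^2=\int_{K\times K}\int_{Le_\kappa L}|\beta(k_1,k_2)|^2<\infty\quad\text{for all compact }\kappa\subset\mathfrak c_0. \tag{4}$$
With $\iota(nl)=k_1nlk_2^{-1}$, define $\omega_\beta$ by its pairing with compactly supported forms $\eta$:
$$\int_Ddz\wedge\omega_\beta\wedge\eta=\int_{K\times K}\int_{D^P}\delta(l)^{-1/2}\,dn\wedge dl\wedge\beta(k_1,k_2)\wedge\iota^*\eta . \tag{5}$$
This is a $\bar\partial$-closed $(0,q)$-form with locally square-integrable coefficients. Let $\mathcal F(D)$ be the Fréchet space of these forms, with seminorms (4). For compact $H$ this agrees with the previous definition.

### Results

**Theorem A.** *For every pair $(\mathfrak h,\mathfrak c)$ the following hold.*

1. *There is a continuous $G\times G$-equivariant linear map $E:L^2_{\mathfrak c}(G)\to\mathcal F(D_{\mathfrak c})$ with $bEf=f$ for all $f$.*
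2. *If $\omega\in\mathcal F(D_{\mathfrak c})$ has a boundary value $f\in L^2(G)$, then $f\in L^2_{\mathfrak h}(G)$.*
3. *If moreover $\omega$ is zero in $H^q(D_{\mathfrak c},\mathcal O)$, then $f=0$.*

*Consequently $E$ embeds $L^2_{\mathfrak c}(G)$ as an invariant Hilbert space $\mathcal H^2(D_{\mathfrak c})\subset H^q(D_{\mathfrak c},\mathcal O)$, and*
$$b:\bigoplus_{(\mathfrak h,\mathfrak c)}\mathcal H^2(D_{\mathfrak c})\longrightarrow L^2(G)$$
*is a unitary isomorphism. A function belongs to $L^2_{\mathfrak h}(G)$ if and only if it is a sum of $L^2$ boundary values of forms in the spaces $\mathcal F(D_{\mathfrak c})$ belonging to $\mathfrak h$.*

For $SL(2,\mathbb R)$ there are three tubes, with $q=0,0,1$, as in [GG]. The core of the proof is the following substitute for Olshanski's semigroup of contractions.

**Theorem B.** *Let $H$ be compact and $\varepsilon>0$. For every Harish-Chandra parameter $\lambda\in\mathfrak c$ there is a smooth $\bar\partial$-closed $(0,q)$-form $\Theta_\lambda$ on $D$, with values in $\mathrm{HS}(\pi_\lambda)$, such that*
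$$(z\mapsto g_1zg_2)^*\Theta_\lambda=\pi_\lambda(g_1)\Theta_\lambda\pi_\lambda(g_2),\qquad \langle b\Theta_\lambda,\varphi\rangle=\pi_\lambda(\varphi),$$
$$\|\Theta_\lambda(e_Y)\|_{\rm HS}\le C(Y)\,e^{-(1-\varepsilon)\lambda(Y)} .$$

Here and below $C(Y)$ denotes a locally bounded function that is independent of $\lambda$.

The operator $E$ depends on choices, and we do not claim that $b$ is injective on all of the cohomology. We treat group manifolds only, so the question in [GKÓ1] about multiplicities in $L^2(G/H)$ is not settled here.

## 2. Two lemmas on boundary values

**Lemma 1.** *Let $\omega$ be moderate and closed, with $b\omega=f\in L^2(G)$. If $\omega=\bar\partial\eta$ for an arbitrary current $\eta$ on $D$, then $f=0$.*

*Proof.* Put $Q(w)=\sum w_{ij}^2$. For $x\in G$ let $\varphi_t(z)=t^{\dim G/2}e^{-tQ(z-x)}$. Since $Q(gw)=\mathrm{tr}(g^{\top}g\,ww^{\top})$, for small $B$ we have $\mathrm{Re}\,Q(g\exp y-x)\ge\frac14\|g\|^2$ for $y\in B$ and $g$ outside a compact set. So $\varphi_t$ is a test function.

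Let $\vartheta\in C_c^\infty(G)$ equal $1$ near that compact set, and view it as a function on $D\cong G\times C$. Then
$$\int_Gf\varphi_t=\int_D(1-\vartheta)\varphi_t\,dz\wedge\omega\wedge\tau\pm\int_D\varphi_t\,dz\wedge d\vartheta\wedge\eta\wedge\tau .$$
Both terms tend to $0$ as $t\to\infty$. At a Lebesgue point $x$, the left side tends to a positive multiple of $f(x)$. ∎

This proves Theorem A(3), and also the uniqueness of an $L^2$ boundary value.

Define $b^L$ on $D^L$ as in (2). For a test function $\varphi$ put
$$\varphi_{k_1,k_2}(l)=\delta(l)^{-1/2}\int_N\varphi(k_1nlk_2^{-1})\,dn .$$
These are test functions for $L$, with bounds uniform in $k_1,k_2$.

**Lemma 2.** *The form $\omega_\beta$ is moderate, the map $\beta\mapsto\omega_\beta$ is equivariant, and*
$$\langle b\omega_\beta,\varphi\rangle=\int_{K\times K}\langle b^L\beta(k_1,k_2),\varphi_{k_1,k_2}\rangle . \tag{6}$$
*In particular $|\langle b\omega_\beta,\varphi\rangle|\le C_\varphi\|\beta\|_\kappa$ for some $\kappa$ depending on $\varphi$.*

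*Proof.* Moderateness follows from (4), (5) and the Cauchy–Schwarz inequality.

The map $p\mapsto p_1pp_2^{-1}$ multiplies $\delta^{-1/2}dn\wedge dl$ by $\delta(p_1p_2)^{1/2}$. By (3), the inner integral in (5), as a function of $(g_1,g_2)$, is therefore a density on $G/P\times G/P$. This gives equivariance.

The cycle $\gamma_Y$ is transverse to the fibres of $C\to G/P$ and meets each in a translate of the corresponding cycle $\gamma_Y^L$. So $\iota^*\tau$ is a Thom form of $\gamma_Y^L$ in $P\backslash D^P$. By Stokes' theorem we may replace it by $\tau^N\wedge\tau^L$. Here $\tau^L$ is a Thom form of $\gamma^L_Y$ in $L\backslash D^L$, and $\tau^N$ is a Thom form of the base section of $P\backslash D^P\to L\backslash D^L$, whose fibre is $N\backslash N_\mathbb C$.

The integral $\int_N\varphi(k_1nn'lk_2^{-1})dn$ is holomorphic in $n'\in N_\mathbb C$ near $1$ and constant on $N$, hence constant. Integrating over $N_\mathbb C$ first gives (6). The final estimate is again Cauchy–Schwarz. ∎

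## 3. A flow on the flag manifold

In §§3–5 the Cartan subgroup $H=T$ is compact. The chamber determines positive roots, their half sum $\rho$, and fundamental weights $\varpi_j$. Let there be $n$ positive roots, $s$ of them compact, so that $q=2s$.

Let $B^-=T_\mathbb CN^-$ be the negative Borel subgroup, $\mathcal B=G_\mathbb C/B^-$ the flag manifold, and $o$ its base point. The orbit $S=Go\cong G/T$ is open. If $\xi=go\in S$ and $z\xi\in S$, define $\Phi=\Phi(z,\xi)\in i\mathfrak t$ by
$$zg\in G\exp(-\Phi)N^- .$$
Then $\Phi(e_Y,o)=Y$, and $\Phi$ is invariant under the action $(z,\xi)\mapsto(g_1zg_2^{-1},g_2\xi)$.

Outside the holomorphic case, $e_Y$ does not map $S$ into itself. We will find a closed submanifold of codimension $q$ that it does map into $S$, and on which $\Phi$ dominates $Y$.

Let $v$ span $\Lambda^n\mathfrak n^-$. Let $J$ be the invariant Hermitian form on $\Lambda^n\mathfrak g_\mathbb C$ induced by the Killing form, scaled so that $J(v,v)=1$. On $\mathcal X=\mathfrak c\times S$ define the smooth function
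$$p(Y,go)=J(e_Ygv,e_Ygv).$$
It equals $e^{4\rho(\Phi)}$ where $e_Y\xi\in S$. If $p\ne0$, the nilradical at $e_Y\xi$ is complementary to the conjugate Borel subalgebra, so $e_Y\xi$ lies in an open $G$-orbit. Therefore
$$\{(Y,\xi):e_Y\xi\in S,\ \rho(\Phi)\ge0\}\ \text{ is closed in }\mathcal X. \tag{7}$$
On the irreducible $K$-module generated by $v$, the form $J$ is positive definite and $e_Y$ has norm $e^{2\rho(Y)}$. Hence
$$p(Y,\xi)\le e^{4\rho(Y)}\qquad(\xi\in Ko). \tag{8}$$

**Proposition 3.** *There is a closed, $T$-invariant, co-oriented submanifold $\mathcal Z\subset\mathcal X$ of codimension $q$ such that:*

1. *On $\mathcal Z$ we have $e_Y\xi\in S$ and $\varpi_j(\Phi)\ge\varpi_j(Y)$ for all $j$.*
2. *The map $(Y,p):\mathcal Z\to\mathfrak c\times\mathbb R$ is proper.*
3. *The cycle $\{Y\}\times Ko$ meets $\mathcal Z$ only at $(Y,o)$, and transversally.*

*Proof.* **The vector field.** Let $U\supset K$ be the compact real form, and let $\mathrm{pr}:i\mathfrak u\to i\mathfrak t$ be the orthogonal projection. For $\xi=uo\in\mathcal B$ with $u\in U$, put
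$$R(\xi)=\mathrm{Ad}(u)\rho-\mathrm{pr}\,\mathrm{Ad}(u)\rho .$$
This vanishes exactly at the $T$-fixed points. By the Iwasawa decomposition there is a unique $W(\xi)\in\mathrm{Ad}(u)(i\mathfrak t+\mathfrak n^-)$ with $W-R\in\mathfrak u$. The $\mathfrak t_\mathbb C$-component of $W$ lies in $\mathfrak t$.

Let $\mathfrak t^\perp\subset\mathfrak g$ be the orthogonal complement of $\mathfrak t$. Since $Y$ is regular, $\mathfrak t^\perp\cap\mathrm{Ad}(e_Y)^{-1}\mathfrak t^\perp=0$. Counting dimensions, we can write uniquely
$$W=\mathrm{Ad}(e_Y)^{-1}X'-X,\qquad X\in\mathfrak t^\perp,\quad X'\in\mathfrak g .$$
Define $V_Y(\xi)=X\cdot\xi$. This is a smooth $T$-invariant vector field on the compact manifold $\mathcal B$, depending smoothly on $Y$.

**Monotonicity.** Suppose a trajectory starts at $\xi=go$ with $e_Y\xi=g'o$, where $g,g'\in G$. Solve $\dot g=Xg$ and $\dot g'=X'g'$ along it. Since $W$ fixes $\xi$, both relations persist. So the flow preserves $S\cap e_Y^{-1}S$.

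The element $c=g'^{-1}e_Yg\in B^-$ satisfies $c^{-1}\dot c=-\mathrm{Ad}(g)^{-1}W$. Modulo $\mathfrak n^-$ we may replace $g$ by $u$ here. Thus $\dot\Phi=\mathrm{pr}\,\mathrm{Ad}(u)^{-1}R$, and for dominant $\nu$
$$\nu(\dot\Phi)=\langle\nu,\rho\rangle-\langle\mathrm{pr}\,\mathrm{Ad}(u)\nu,\ \mathrm{pr}\,\mathrm{Ad}(u)\rho\rangle\ge0,\qquad \rho(\dot\Phi)=|R|^2. \tag{9}$$
The inequality holds because the two projections lie in the convex hulls of the Weyl orbits of $\nu$ and $\rho$ [Ko1].

**The fixed point $o$.** By $T$-invariance, $V_Y(o)=0$, and the linearization acts on each root plane by a complex scalar. For a positive root vector $E_\alpha$, orthogonality of weight spaces gives
$$p\big(Y,\exp t(E_\alpha+\bar E_\alpha)\,o\big)=e^{4\rho(Y)}\Big(1-t^2(1-e^{-2\alpha(Y)})J(E_\alpha v,E_\alpha v)+O(t^3)\Big).$$
The number $J(E_\alpha v,E_\alpha v)=2\rho([\bar E_\alpha,E_\alpha])$ is positive for compact $\alpha$ and negative for noncompact $\alpha$. Near $o$, $|R|$ is comparable to the distance from $o$. So (9) shows that $o$ is hyperbolic, attracting on the compact root planes and repelling on the noncompact ones.

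Let $\mathcal Z$ be the union over $Y$ of the unstable manifolds of $o$. It is an injectively immersed, $T$-invariant, co-orientable manifold of codimension $q$. Backward trajectories in it converge to $o$, so (9) gives assertion 1. It also gives $p>e^{4\rho(Y)}$ away from $o$, and then (8) gives assertion 3.

**Properness.** Let $Y$ range over a compact set. On the boundaries of small unstable discs we have $p\ge e^{4\rho(Y)}+c_1$ for some $c_1>0$. On the subset of $\mathcal X$ defined by this inequality, $|R|$ is bounded away from zero. Otherwise its points would accumulate in $\mathcal B$ at a $T$-fixed point. Such a point lies in an open orbit, hence in $S$, hence in $Ko$, which contradicts (8).

By (9), $\rho(\Phi)$ therefore grows at least linearly in time after a trajectory leaves the disc. This proves assertion 2 for the manifold topology of $\mathcal Z$. It follows that $\mathcal Z$ is closed and embedded. ∎

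## 4. A Thom form of polynomial growth

The flow does not give growth exponents that are uniform in $Y$. We obtain them from semialgebraic geometry. Write $a(z,\xi)=z\xi$, and measure forms on $D\times S$ in an invariant metric.

**Proposition 4.** *Let $\varepsilon\in(0,1)$ be rational. There is a smooth closed $G$-invariant $q$-form $\chi$ on $C\times S$ with $\int_{\gamma_Y\times\{\xi\}}\chi=1$, whose pullback to $D\times S$ has these properties.*

1. *At points $(e_Y,\xi)$ of its support, $e_Y\xi\in S$ and $\varpi_j(\Phi)\ge(1-\varepsilon)\varpi_j(Y)$ for all $j$.*
2. *There are an integer $m>0$ and a function $w\in L^1(S)\cap L^2(S)$ such that, at these points,*
$$|\chi|\,\|da\|^s\,e^{-m\rho(\Phi)}\le C(Y)\,w(\xi).$$

We use the following standard facts. "Nash" means smooth and semialgebraic.

* A compact semialgebraic set has a triangulation compatible with finitely many given semialgebraic subsets [BCR, §9.2].
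* A continuous semialgebraic function is bounded by a constant times a power of any proper continuous semialgebraic function that is $\ge1$ [BCR, §2.6].
* On an affine Nash manifold, continuous semialgebraic functions can be uniformly approximated by Nash functions [BCR, §8.8; Sh].
* An affine Nash manifold is Nash diffeomorphic to the interior of a compact Nash manifold with boundary [Sh, Ch. VI].

Call a smooth form *tame* if it and its differential are bounded by continuous semialgebraic functions. Tame forms compute de Rham cohomology. Indeed, pushing inward along a collar preserves tameness and gives a homotopy equivalence with the forms smooth up to the boundary. For a Nash action of $T$, averaging and filtering by polynomial degree show that the tame Cartan complex computes $H_T^*$.

*Proof of Proposition 4.* Identify $Y$ with $e_Y$. Then $\mathcal X$ is an affine Nash manifold, and $p$, $e^{\nu(Y)}$, $e^{\nu(\Phi)}$ are semialgebraic for rational $\nu$. Let $\mathcal A_0$ be the semialgebraic set defined by the conditions in Proposition 3(1). It is closed by (7).

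**Step 1.** *The class $[\mathcal Z]\in H^q_T(\mathcal X)$ vanishes on the complement of a closed, invariant, semialgebraic set $\mathcal A\subset\mathcal A_0$ on which $(Y,p)$ is proper.*

Let $\Sigma$ be a product of odd spheres of large dimension with its standard free $T$-action. For an invariant set $\mathcal Y$ write $\mathcal Y'=\Sigma\times_T\mathcal Y$, so that $H^q_T(\mathcal Y)=H^q(\mathcal Y')$.

Embed $\mathcal X'$ densely in a compact semialgebraic set $\overline{\mathcal X'}$ so that $(Y,p)$ extends continuously to a compactification of $\mathfrak c\times\mathbb R$. Let $\mathcal E$ be the part of $\overline{\mathcal X'}\setminus\mathcal X'$ lying over $\mathfrak c\times\mathbb R$. Then $(Y,p)$ is proper on a closed subset of $\mathcal X'$ exactly when the closure of that subset misses $\mathcal E$. In particular the closure of $\mathcal Z'$ misses $\mathcal E$.

Triangulate compatibly with $\mathcal X'$, $\mathcal A_0'$ and $\mathcal E$, and subdivide barycentrically. Let $e(x)$ be the sum of the barycentric coordinates of $x$ at vertices in $\mathcal E$. Then $e>0$ on $\mathcal E$, so $(Y,p)$ is proper on $\mathcal A_1=\mathcal A_0'\cap\{e=0\}$.

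Let $h_t$, for $t\ge1$, multiply those coordinates by $t$ and renormalize. It preserves open simplices, hence preserves $\mathcal X'$ and $\mathcal A'_0$. On compact subsets of $\{e>0\}$ it converges uniformly, as $t\to\infty$, to a map into $\mathcal E$.

A compact subset of $\mathcal X'\setminus\mathcal A_1$ is the union of a compact set disjoint from $\mathcal A_0'$ and a compact set in $\{e>0\}$. For large $t$, $h_t$ moves both off $\mathcal Z'$. So $[\mathcal Z']$ vanishes on every cycle in $\mathcal X'\setminus\mathcal A_1$. Take $\mathcal A$ to be the projection to $\mathcal X$ of the preimage of $\mathcal A_1$ in $\Sigma\times\mathcal X$. It has the stated properties because $\Sigma$ is compact.

**Step 2.** Choose proper continuous semialgebraic functions $r\ge1$ on $\mathcal X$ and $r_0\ge1$ on $\mathfrak c$, with $r$ invariant. On $\mathcal A$ the function $r_0p\ge1$ is proper, so $r<c(r_0p)^k$ there for some $c$ and $k$. Put
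$$O=\{e_Y\xi\in S,\quad \varpi_j(\Phi)>(1-\varepsilon)\varpi_j(Y)\text{ for all }j,\quad r<c(r_0p)^k\}.$$
This is an invariant semialgebraic open neighbourhood of $\mathcal A$. By (7), assertion 1 holds on its closure $\bar O$. Every continuous semialgebraic function on $\bar O$ is bounded by $C(Y)p^{k'}$, with $k'$ independent of $Y$.

Represent $[\mathcal Z]$ by a tame equivariantly closed form $\chi_0$. By Step 1, $\chi_0=d_T\eta$ on $\mathcal X\setminus\mathcal A$ with $\eta$ tame. Choose a Nash function that is negative on $\mathcal A$ and exceeds $1$ off $O$. Compose it with a smooth step function and average over $T$. This gives an invariant tame function $\vartheta$ that equals $1$ off $O$ and vanishes on a semialgebraic neighbourhood of $\mathcal A$.

The form $\chi_0-d_T(\vartheta\eta)$ represents $[\mathcal Z]$, is supported in $\bar O$, and is bounded by a constant times a power of $r$.

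**Step 3.** We have $G\times_T\mathcal X\cong C\times S$ by $[g,Y,\xi]\mapsto(\mathrm{Ad}(g)Y,g\xi)$. The Chern–Weil map for the invariant connection on $G\to G/T$ turns the form of Step 2 into a closed invariant form $\chi$ dual to $G\times_T\mathcal Z$. Proposition 3(3) gives $\int_{\gamma_Y}\chi=1$, after a choice of sign.

On $\bar O$, the quantities $|\chi|$, $\|da\|$ and the density $j$ of the invariant measure of $S$ relative to the $U$-invariant measure of $\mathcal B$ are bounded by continuous semialgebraic functions. So Step 2 gives assertion 2 with $w=\min(1,1/j)$. ∎

## 5. Proof of Theorem B

Let $\mathcal L_\lambda$ be the line bundle on $\mathcal B$ whose sections satisfy $F(xc)=c^{\lambda+\rho}F(x)$ for $c\in B^-$. We use the following results of Schmid ([Sc1]; see also [Sc2, §4] and [WW]), and only for dominant $\lambda$ far from the walls.

> The $L^2$ harmonic $(0,s)$-forms on $S$ with values in $\mathcal L_\lambda$ realize $\pi_\lambda^*$. They inject into the Dolbeault cohomology $H^s(S,\mathcal L_\lambda)$, and $\bar\partial$ has closed range on smooth forms.

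By Hodge duality, $\pi_\lambda$ acts on the space $\mathcal H_\lambda$ of $L^2$ harmonic $(n,n-s)$-forms with values in $\mathcal L_\lambda^{-1}$. For $u\in\mathcal H_\lambda$, let $\psi_u$ be the harmonic $(0,s)$-form with $\int_S\psi_u\wedge\phi=\langle\phi,u\rangle$ for all $L^2$ forms $\phi$. We need two consequences.

**(a)** By Schur orthogonality, evaluation of $u$ or $\psi_u$ at a point has Hilbert–Schmidt norm $d_\lambda^{1/2}$. The formal degree $d_\lambda$ is polynomially bounded in $\lambda$ and bounded away from zero.

**(b)** The harmonic projections of smooth, compactly supported, $\bar\partial$-closed $(n,n-s)$-forms are dense in $\mathcal H_\lambda$. Indeed, by Hahn–Banach a nonzero $\psi_u$ pairs nontrivially with some compactly supported closed current, which can be smoothed within its class. So these projections form a nonzero invariant subspace of an irreducible representation.

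### Step 1: parameters far from the walls

Take $\chi$ and $m$ from Proposition 4, enlarging $m$ so that Schmid's results apply to every $\lambda'=\lambda+m\rho$. Write $\pi'=\pi_{\lambda'}$. The action of $G_\mathbb C$ identifies $a^*\mathcal L_{\lambda'}$ holomorphically with the pullback of $\mathcal L_{\lambda'}$ from $S$. For $u,u'\in\mathcal H_{\lambda'}$ define, by integration over the fibre,
$$\langle\Theta' u',u\rangle=\int_S\chi^{0,q}\wedge a^*\psi_u\wedge u' . \tag{10}$$
This makes sense because $z\xi\in S$ on the support of $\chi$.

The identification of line bundles multiplies norms by $e^{-(\lambda'+\rho)(\Phi)}$. By (a) and Proposition 4, the operator-valued integrand at $(e_Y,\xi)$ has Hilbert–Schmidt norm at most
$$C(Y)\,d_{\lambda'}\,e^{-(1-\varepsilon)\lambda(Y)}\,w(\xi). \tag{11}$$
So $\Theta'$ is a continuous equivariant $(0,q)$-form, with $\|\Theta'(e_Y)\|\le C(Y)d_{\lambda'}e^{-(1-\varepsilon)\lambda(Y)}$. The integrand is $\bar\partial$-closed and $S$ is complete. Cutoffs on $S$ with gradients tending to zero show that $\bar\partial\Theta'=0$.

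We claim that
$$\langle b\Theta',\varphi\rangle=\pi'(\varphi). \tag{12}$$
Fix $\varphi$, $\tau$ and $u$. For an $L^2$ form $\phi$ of type $(n,n-s)$ put
$$\ell(\phi)=\int_{D\times S}\varphi\,dz\wedge\chi\wedge a^*\psi_u\wedge\phi\wedge\tau,\qquad \ell_0(\phi)=\int_G\varphi(g)\int_Sg^*\psi_u\wedge\phi\;dg .$$
Only $\chi^{0,q}$ contributes to $\ell$, so (12) says that $\ell=\ell_0$ on $\mathcal H_{\lambda'}$. Both functionals are bounded on $L^2$; for $\ell$ this uses $w\in L^2$. By Stokes' theorem both vanish on $\bar\partial C_c^\infty$.

On a complete manifold, a closed $L^2$ form differs from its harmonic projection by an element of the closure of $\bar\partial C_c^\infty$. By (b), it therefore suffices to prove $\ell(\phi)=\ell_0(\phi)$ for smooth closed $\phi$ with compact support.

For such $\phi$, the value $\ell(\phi)$ is independent of $Y$ and $\tau$. Shrink $B$ and $Y$ so that $\exp(\bar B)\,\mathrm{supp}\,\phi\subset S$. Then $\varphi\,dz\wedge a^*\psi_u\wedge\phi$ is a smooth closed form on all of $G\exp B\times S$. Integrating over $G$ gives a closed $2n$-form $\eta$ on $B\times S$, supported in $B\times\mathrm{supp}\,\phi$. Contracting $B$ shows that $\eta$ is cohomologous, with the same support condition, to the pullback of $\eta|_{\{0\}\times S}$. Hence
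$$\ell(\phi)=\int_{\gamma_Y\times S}\chi\wedge\eta=\Big(\int_{\gamma_Y}\chi\Big)\int_{\{0\}\times S}\eta=\ell_0(\phi).$$
This proves (12).

### Step 2: smoothing

Give $D$ an invariant Hermitian metric for which $\log\alpha(Y)$ is $\varepsilon$-Lipschitz for each simple root $\alpha$. It is complete by (1). So $\mathbb D=\bar\partial+\bar\partial^*$ is essentially self-adjoint, with propagation speed at most one [Ch].

Choose an even function $h$ with $h(0)=1$ and $\hat h\in C_c^\infty(-1,1)$. Put $h_1(x)=(1-h(x))/x^2$ and $Q=\bar\partial^*h_1(\mathbb D)$. The operators $h(\mathbb D)$ and $Q$ are invariant, are bounded on $L^2$, and move supports by at most one. They therefore act on locally $L^2$ forms. The first has a smooth kernel, and
$$1-h(\mathbb D)=\bar\partial Q+Q\bar\partial .$$

Put $\Theta''=h(\mathbb D)\Theta'$. It is smooth, closed and equivariant. It differs from $\Theta'$ by $\bar\partial$ of a moderate form, so it satisfies (12).

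On the unit ball about $e_Y$ the chamber coordinate $Y'$ satisfies $\lambda(Y')\ge e^{-\varepsilon}\lambda(Y)$. So each derivative of $\Theta''$ at $e_Y$ is bounded by $C(Y)d_{\lambda'}e^{-(1-2\varepsilon)\lambda(Y)}$. By equivariance, $\Theta''(e_Y)$ is a smooth vector for $G\times G$, and for fixed $x_1,x_2\in U(\mathfrak g)$
$$\|\pi'(x_1)\Theta''(e_Y)\pi'(x_2)\|_{\rm HS}\le C(Y)\,d_{\lambda'}\,e^{-(1-2\varepsilon)\lambda(Y)}. \tag{13}$$

### Step 3: translation to $\lambda$

Let $F$ be the irreducible finite-dimensional representation with lowest weight $-m\rho$. It has a nondegenerate invariant Hermitian form, since $T$ is compact. This gives an invariant Hermitian form $(\cdot,\cdot)$ on $\mathcal V=\mathcal H_{\lambda'}^\infty\otimes F$.

By Kostant [Ko2], the Casimir operator $\Omega$ satisfies $\prod_\nu(\Omega-c_\nu)=0$ on $\mathcal V$. Here $\nu$ runs over the weights of $F$ with multiplicity, and $c_\nu=|\lambda'+\nu|^2-|\rho|^2$. For $\nu\ne-m\rho$, the weight $m\rho+\nu$ is a nonzero sum of positive roots, so
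$$c_\nu-c_{-m\rho}=2\langle\lambda,m\rho+\nu\rangle+|m\rho+\nu|^2$$
has a positive lower bound independent of $\lambda$. Thus
$$\Pi=\prod_{\nu\ne-m\rho}\frac{\Omega-c_\nu}{c_{-m\rho}-c_\nu}$$
is the projection onto the component with infinitesimal character $\lambda$. It is symmetric for $(\cdot,\cdot)$, has fixed order $k$, and has coefficients polynomially bounded in $\lambda$.

By Zuckerman's translation theorem [Zu], the $K$-finite part of $\Pi\mathcal V$ is the Harish-Chandra module of $\pi_\lambda$. The form is nondegenerate on this irreducible module, hence definite. Change its sign if necessary to make it positive. The completion of $\Pi\mathcal V$ is then the space of $\pi_\lambda$, and
$$\|\Pi x\|_{\pi_\lambda}^2=(\Pi x,x)\le C(1+|\lambda|)^{k}\|x\|_k^2, \tag{14}$$
where $\|\cdot\|_k$ is the Hilbert Sobolev norm of order $k$.

Using $(\cdot,\cdot)$, regard $\Theta''(z)\otimes F(z)$ as a form with values in the completed tensor product of $\mathcal V$ and $\bar{\mathcal V}$. Define
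$$\Theta_\lambda(z)=(\Pi\otimes\bar\Pi)\big(\Theta''(z)\otimes F(z)\big).$$
It is smooth, equivariant and closed, since $F(z)$ is holomorphic. A test function times a matrix entry of $F$ is a test function. So (12) shows that $\Theta''\otimes F$ has boundary value $\pi'\otimes F$, and therefore $\Theta_\lambda$ has boundary value $\pi_\lambda$.

By (13) and (14), $\|\Theta_\lambda(e_Y)\|$ is at most $C(Y)e^{-(1-2\varepsilon)\lambda(Y)}$ times a fixed polynomial in $|\lambda|$. Since $|\lambda|\le C(Y)\lambda(Y)$, that polynomial is at most $C(Y)e^{\varepsilon\lambda(Y)}$. As $\varepsilon$ was arbitrary, Theorem B follows. ∎

## 6. Proof of Theorem A(1)

Return to a general pair $(\mathfrak h,\mathfrak c)$ and apply Theorem B to $M$. If $M$ is trivial, put $\Theta_\lambda=1$. For $\sigma=\pi_\lambda\otimes\zeta\in\widehat L_{\mathfrak c}$ define a form on $D^L$ by
$$\Theta_\sigma(x\,e_{Y_Z}\,z)=\zeta(x)\,e^{-d\zeta(\tilde Y_Z)}\,\Theta_\lambda(z),\qquad x\in Z_L,\ z\in Me_{Y_M}M .$$
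It is well defined by equivariance under $Z_L\cap M$. It is closed and $L\times L$-equivariant. Theorem B and a contour shift in the central variables give
$$\langle b^L\Theta_\sigma,\varphi\rangle=\sigma(\varphi). \tag{15}$$

In an irreducible root system any two nonzero dominant vectors have positive inner product. Decomposing along the simple factors of $\mathfrak g_\mathbb C$, we get
$$\lambda(Y_M)\le\sum_j|\Lambda_{\sigma,j}|\,|Y_j|\le c\,\Lambda_\sigma(Y),$$
with $c$ depending only on $G$. Choose $\varepsilon\le1/(2c)$. Then
$$\|\Theta_\sigma(e_Y)\|_{\rm HS}\le C(Y)\,e^{-\Lambda_\sigma(Y)/2}. \tag{16}$$

Realize $\pi_\sigma$ on functions on $K$, and normalize measures by $dg=\delta(l)^{-1}dn\,dl\,dk$ for $g=nlk$. Then $\pi_\sigma(\varphi)$ has integral kernel $\sigma(\varphi_{k_1,k_2})$. Write $\hat f_\sigma(k_2,k_1)$ for the kernel of $\hat f_\sigma$, and extend it to $G\times G$ by the transformation law of the induced representation.

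First let $\hat f$ be bounded and compactly supported in $\widehat L_{\mathfrak c}$. Put
$$\beta_f(g_1,g_2)=\int_{\widehat L_{\mathfrak c}}\mathrm{tr}\big(\Theta_\sigma\,\hat f_\sigma(g_2,g_1)\big)\,\mu(\sigma)\,d\sigma .$$
Equivariance of $\Theta_\sigma$ gives (3), and $f\mapsto\beta_f$ commutes with $G\times G$. The Plancherel theorem for the abelian group $Z_L$ and Schur orthogonality for $M\times M$ give
$$\|\beta_f\|_\kappa^2\le C_\kappa\int_{\widehat L_{\mathfrak c}}\Big(d_\lambda^{-2}\mu(\sigma)\sup_{Y\in\kappa}\|\Theta_\sigma(e_Y)\|^2\Big)\|\hat f_\sigma\|^2\,\mu(\sigma)\,d\sigma .$$
On $\kappa$ we have $\Lambda_\sigma(Y)\ge c_\kappa|\Lambda_\sigma|$. By (16) and the polynomial growth of $\mu$, the factor in parentheses is bounded. So $Ef=\omega_{\beta_f}$ extends continuously to $L^2_{\mathfrak c}(G)$.

Finally, (6) and (15) give
$$\langle bEf,\varphi\rangle=\int\!\!\int_{K\times K}\mathrm{tr}\big(\sigma(\varphi_{k_1,k_2})\hat f_\sigma(k_2,k_1)\big)\,\mu\,d\sigma=\int\mathrm{tr}\big(\pi_\sigma(\varphi)\hat f_\sigma\big)\,\mu\,d\sigma=\int_Gf\varphi .$$
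By the estimate in Lemma 2 this persists for all $f\in L^2_{\mathfrak c}(G)$. ∎

## 7. Proof of Theorem A(2)

The Casimir argument below is in the spirit of [CM]. Suppose $b\omega_\beta=f\in L^2(G)$. Choose a positive continuous weight on $\mathfrak c_0$ for which $\beta$ is square integrable over all of $K\times K\times D^L$. Let $\mathcal K$ be the Hilbert space of all families, not necessarily closed, that satisfy (3) and have finite weighted norm. It is a unitarily induced representation of $G\times G$.

Let $\mathcal G\subset\mathcal K\oplus L^2(G)$ be the closed span of the translates of $(\beta,f)$, and let $V\subset L^2(G)$ be the closed span of the translates of $f$. By Lemma 2, every $(\beta',f')\in\mathcal G$ satisfies $b\omega_{\beta'}=f'$. So the projection $\mathcal G\to\mathcal K$ is injective, by Lemma 1. The projection $\mathcal G\to V$ has dense range. Polar decomposition of the two projections shows that $V$ is unitarily equivalent to a subrepresentation of $\mathcal K$.

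Write $L=M'\times A$, where $A=\exp\mathfrak a$ and $M'$ has compact centre. The group $\Delta A$ acts trivially on $D^L$, and $H/A$ is compact. So the $L^2$ forms on $D^L$ embed in a multiple of $L^2((L\times L)/\Delta A)$. Therefore $\mathcal K$ embeds in a multiple of
$$\int^\oplus\mathrm{Ind}_P^G(\sigma_1\otimes e^{i\nu})\boxtimes\mathrm{Ind}_P^G(\sigma_2\otimes e^{-i\nu})\;d\sigma_1\,d\sigma_2\,d\nu ,$$
where $d\sigma_1$ and $d\sigma_2$ are the Plancherel measure of $M'$.

On $V\subset L^2(G)$ the left and right Casimir operators agree. In this integral their difference is $c(\sigma_1)-c(\sigma_2)$, where $c$ is the Casimir eigenvalue for $M'$. On each continuous family in the Plancherel formula of $M'$, the function $c$ is a nonconstant polynomial and the measure is absolutely continuous. So its level sets there are null.

By Fubini's theorem, $V$ is carried by the part where $\sigma_1$ and $\sigma_2$ are both in the discrete series. The representations $\mathrm{Ind}_P^G(\sigma_1\otimes e^{i\nu})$ with $\sigma_1$ discrete are those of the $\mathfrak h$-series. Distinct series are disjoint, so $V\subset L^2_{\mathfrak h}(G)$. ∎

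This completes the proof of Theorem A.

## 8. The Hardy norm

As in [GKÓ2], we constructed $\mathcal H^2(D)$ spectrally. When $\mathfrak k$ is semisimple, so that $G$ has no Hermitian factor, its norm also has the classical form of a supremum over cycles approaching the edge.

Give $\Gamma_Y$ the measure $dg\,dk$. For small $Y$ put
$$N_Y(\omega)=\sup\Big\{\Big|\int_{\Gamma_Y}\varphi\,dz\wedge\omega\Big|:\ \|\varphi\|_{L^2(\Gamma_Y)}\le1\Big\},$$
the supremum being over test functions whose ball contains $\gamma_Y$. This is the least $L^2$ norm of a density on $\Gamma_Y$ with the same periods as $\omega$.

**Proposition 5.** *Let $\mathfrak k$ be semisimple and $\omega\in\mathcal F(D)$. Then $\omega$ has an $L^2$ boundary value if and only if $\sup_YN_Y(\omega)<\infty$, and in that case $\|b\omega\|=\sup_YN_Y(\omega)$.*

*Proof.* For $y\in i\mathfrak g$ the right derivative $R_y$ is symmetric on $L^2(G)$. So $t\mapsto\|\varphi(\cdot\exp ty)\|^2$ is convex, and
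$$\|\varphi(\cdot\exp y)\|^2\ge\|\varphi\|^2+2\langle R_y\varphi,\varphi\rangle .$$
Since $\mathfrak g^K=0$, the mean of $y$ over $-\gamma_Y$ is zero. Hence $\|\varphi\|_{L^2(\Gamma_Y)}\ge\|\varphi\|_{L^2(G)}$, which gives $N_Y(\omega)\le\|b\omega\|$.

Conversely, $\|\varphi\|_{L^2(\Gamma_Y)}\to\|\varphi\|_{L^2(G)}$ as $Y\to0$. So $|\langle b\omega,\varphi\rangle|\le\sup_YN_Y(\omega)\,\|\varphi\|_{L^2(G)}$, and the Riesz representation theorem finishes the proof. ∎
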